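# OPTIMAL RATES OF AGGREGATION FOR ARBITRARY CLASSES

Claude

*Autonomous unpublished manuscript*

We study the smallest remainder term in a sharp oracle inequality over a class $F$ that need not contain the target. In the Gaussian model, in regression with known design and in density estimation, we characterize it by a minimal energy problem for the kernel $\exp(n\langle v,v'\rangle)$. The characterization identifies the polynomial rates of every class. For convex classes under squared loss it holds up to absolute constants. The main tool, proved by complex analysis, is that the second moment method is sharp for every Gaussian detection problem. For Hölder classes of smoothness $s$ in dimension $d$, misspecification begins to affect the rate at $s=d/4$ if the design is known and at $s=d/3$ if it is not. Entropy bounds place this threshold at $s=d/2$.

**1. Introduction.** A basic question in statistical learning is how closely one can approach the risk of the best element of a given class, when the class may be wrong. The answer is known for finite dictionaries and for a few sets built from them. Here we consider arbitrary classes.

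Let $H$ be a separable Hilbert space, $\mathcal M\subset H$ a closed convex set of possible targets, and $F\subset\mathcal M$ a nonempty class. We observe i.i.d. $Z_1,\dots,Z_n$ with distribution $P_\mu$, $\mu\in\mathcal M$, in one of three models.

- **(G)** *Gaussian model.* $Z=\mu+\xi$, where $\xi$ is a standard Gaussian white noise on $H$.
- **(R)** *Regression and classification.* $Z=(X,Y)$, where $X$ has a known distribution $\nu$, $|Y|\le1$ and $E(Y|X)=\mu(X)$. Here $H=L_2(\nu)$ and the elements of $\mathcal M$ are bounded by $1/2$. Replacing $Y$ by a random sign with mean $Y$, we may and do assume that $Y=\pm1$.
- **(D)** *Density estimation.* $Z$ has density $\mu$ with respect to a probability measure $\nu$. Here $H=L_2(\nu)$ and $\mathcal M$ consists of densities with values in $[1/2,2]$.

The loss $D(\mu,g)$ is either $\|\mu-g\|^2$ or the Kullback–Leibler divergence $\mathcal K(P_\mu,P_g)$. The optimal rate of aggregation, or minimax regret, is

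$$
(1.1)\qquad V_n(F)=\inf_{\hat\mu}\ \sup_{\mu\in\mathcal M}\Big\{E_\mu D(\mu,\hat\mu)-\inf_{f\in F}D(\mu,f)\Big\},
$$

where $\hat\mu$ ranges over estimators with values in $\mathcal M$. The leading constant in front of the oracle is one.

For $M$ elements, Juditsky, Rigollet and Tsybakov [13] obtained the remainder $(\log M)/n$ by mirror averaging, for a wide family of losses. Later developments include [2, 3, 8, 11, 17]. Convex and linear aggregation were treated by Nemirovski [21] and Tsybakov [27], and for affine estimators in [23].

For general classes there is a complete theory when $\mathcal M=F$ is convex and bounded. The rate is then found by equating the local metric entropy at scale $\delta$ with $n\delta^2$; see [6, 16, 22, 29]. Much less is known under misspecification. For bounded regression and entropy of order $\delta^{-p}$, Rakhlin, Sridharan and Tsybakov [25] proved the upper bounds $n^{-2/(p+2)}$ for $p<2$ and $n^{-1/p}$ for $p>2$. They also gave a class whose regret is at least of order $n^{-1/(p-1)}$. Upper bounds through localized Rademacher averages are given in [18, 19]. To our knowledge, no complexity of $F$ has been shown to determine (1.1), and its order was unknown even for Lipschitz functions of three variables.

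We show that the relevant quantity is the largest $\varepsilon$ for which there are $g\in\mathcal M$ and a random $\mu\in\mathcal M$, with an independent copy $\mu'$, such that

$$
D(\mu,g)-\inf_{f\in F}D(\mu,f)\ge\varepsilon\ \text{ a.s.},\qquad \log E\,e^{n\langle\mu-g,\,\mu'-g\rangle}\le n\varepsilon/32 .
$$

The second expression is the one used in second moment lower bounds for hypothesis testing [12]. That it gives a lower bound for (1.1) is not hard to see. Our main result is that it also gives an upper bound.

For a Hölder ball of smoothness $s$ on $[0,1]^d$, with $p=d/s$, the resulting rates in regression are as follows.

| Setting | Rate | Reference |
|---|---|---|
| Target in $F$ | $n^{-2/(p+2)}$ | classical |
| Any target, known design ($p\ne4$) | $n^{-2/\max(p+2,\,2p-2)}$ | Corollary 5.2 |
| Any target, unknown design | $n^{-2/\max(p+2,\,2p-1)}$ | Theorem 5.1 |
| Any target, estimators in $F$ ($p\ne2$) | $n^{-2/\max(p+2,\,2p)}$ | [25], Proposition 2.1 |

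In particular, in the setting of [25] and for $p>3$, neither $n^{-1/p}$ nor $n^{-1/(p-1)}$ is the rate for Hölder classes.

Section 2 shows that mixing elements of $F$ is not enough. Section 3 defines the complexity, and Section 4 proves the characterization and the theorem on detection. Section 5 contains examples and the case of unknown design.

**2. Suboptimality of mixtures.** It is shown in [13] that an optimal aggregate must in general leave the dictionary and use its convex hull. For large classes it must leave the convex hull as well.

Fix $s>0$ and $d\ge1$, and put $\ell=\lceil s\rceil-1$ and $p=d/s$. Let $\Sigma$ be the set of functions $f:[0,1]^d\to[-1/2,1/2]$ whose partial derivatives up to order $\ell$ are bounded by one, those of order $\ell$ being $(s-\ell)$-Hölder with constant one.

PROPOSITION 2.1. *Consider model (R) with uniform design on $[0,1]^d$ and $\mathcal M=\{\mu:|\mu|\le1/2\}$. There is $c=c(s,d)>0$ such that every estimator $\hat f$ with values in $\Sigma$ satisfies*

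$$
\sup_{\mu\in\mathcal M}\Big\{E_\mu\|\hat f-\mu\|^2-\inf_{f\in\Sigma}\|f-\mu\|^2\Big\}\ge c\,n^{-1/p}.
$$

The proof is in Section 6. A related bound for estimators confined to a class appears in [18]. Since $\Sigma$ is convex, the proposition covers empirical risk minimization, mirror averaging over any subset of $\Sigma$, and the star algorithm of [2]. By Theorem 5.1, all of them are polynomially suboptimal when $p>2$.

The reason is the following. If the residual of a current fit is correlated with the fine details of some $f\in F$, then the residual has structure. An unrestricted estimator can profit from this structure without being able to find $f$. What matters is therefore whether the structure can be detected.

**3. The energy radius.** In Sections 3 and 4, all priors have finite support. For a random vector $v\in H$ with finitely many values, an independent copy $v'$, an independent white noise $\xi$ and $t>0$, put

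$$
I_t(v)=E\,e^{t\langle v,v'\rangle},\qquad G_t(v)=\mathcal K\big(\mathrm{law}(\sqrt t\,v+\xi),\ \mathrm{law}(\xi)\big).
$$

The *energy* $I_t(v)$ is the second moment of the likelihood ratio of these two laws. By Jensen's inequality,

$$
(3.1)\qquad G_t(v)\le\log I_t(v).
$$

For $K\subset H$, let $\mathcal E_t(K)$ be the infimum of $I_t(v)$ over $v$ with values in $K$. Write

$$
\Delta(\mu,g)=D(\mu,g)-\inf_{f\in F}D(\mu,f).
$$

DEFINITION 3.1. The *energy radius* $\varepsilon_t=\varepsilon_t(F)$ is the supremum of all $\varepsilon\ge0$ for which there are a fixed $g\in\mathcal M$ and a random $\mu\in\mathcal M$ such that

$$
(3.2)\qquad \Delta(\mu,g)\ge\varepsilon\ \text{ a.s.},\qquad I_t(\mu-g)\le e^{t\varepsilon/32}.
$$

To compare this with entropy, take the squared loss and let $\mu$ be uniform on $N$ points of $F$ whose differences from $g$ are orthogonal with squared norm $\varepsilon$. The energy is $1+(e^{t\varepsilon}-1)/N$, so (3.2) asks that $\log N$ be at least of order $t\varepsilon$. In general, however, $\mu$ may lie far from $F$, and small inner products matter.

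By Jensen's inequality, $t^{-1}\log I_t$ is nondecreasing in $t$, so $\varepsilon_t$ is nonincreasing. Suppose now that the loss is squared and $F$ is star-shaped about a point $f_0$. For $t<t'$, contract $\mu$ and $g$ towards $f_0$ by the factor $\sqrt{t/t'}$. This shows that

$$
(3.3)\qquad t\mapsto t\varepsilon_t\ \text{ is nondecreasing.}
$$

If moreover $\operatorname{diam}F>t^{-1/2}$, then $F$ contains a segment $[g-u,g+u]$ with $t\|u\|^2=1/16$. Taking $\mu=g\pm u$ and using $\cosh x\le e^{x^2/2}$, we get

$$
(3.4)\qquad \varepsilon_t\ge1/(16t).
$$

We will use three facts about the models. First, both losses are Bregman divergences, convex and continuous in the second argument. For every random $\mu$ with mean $\bar\mu$,

$$
(3.5)\qquad ED(\mu,g)=ED(\mu,\bar\mu)+D(\bar\mu,g),\qquad \tfrac14\|\mu-g\|^2\le D(\mu,g)\le\|\mu-g\|^2 .
$$

In particular, Bayes estimators are posterior means. Second, the mixture $EP_\mu$ satisfies

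$$
(3.6)\qquad \mathcal K(EP_\mu,P_g)\ge\tfrac14\|\bar\mu-g\|^2 .
$$

In (R) and (D) this holds because $EP_\mu=P_{\bar\mu}$. In (G), $P_{\bar\mu}$ minimizes $\mathcal K(\cdot,P_g)$ among laws with mean $\bar\mu$. Third,

$$
(3.7)\qquad \int\frac{dP_\mu\,dP_{\mu'}}{dP_g}\le\exp B_g(\mu-g,\mu'-g),
$$

where $B_g$ is a symmetric bilinear form with $0\le B_g(v,v)\le2\|v\|^2$. In the three models, $B_g(v,v')$ equals $\langle v,v'\rangle$, $\int vv'(1-g^2)^{-1}d\nu$ and $\int vv'g^{-1}d\nu$, respectively.

**4. Main results.** In this section $c$ and $C$ denote positive absolute constants.

THEOREM 4.1. *In each of the models (G), (R), (D), for either loss, every class $F$ and every $n\ge1$,*

$$
(4.1)\qquad \tfrac12\,\varepsilon_{4n}(F)\ \le\ V_n(F)\ \le\ \frac Cn\Big(1+\sup_{0<t\le n}t\,\varepsilon_t(F)\Big).
$$

*If the loss is squared and $F$ is star-shaped (for example, convex) with diameter greater than $n^{-1/2}$, then*

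$$
(4.2)\qquad \tfrac18\,\varepsilon_n(F)\le V_n(F)\le C\,\varepsilon_n(F).
$$

Thus, for bounded $\mathcal M$, any class $F$ and $0<\gamma\le1$, we have $V_n=O(n^{-\gamma})$ if and only if $\varepsilon_n=O(n^{-\gamma})$. For the squared loss, $\varepsilon_n$ depends only on the Hilbert geometry of $F$ and $\mathcal M$. Hence (4.2) gives the same rate in (R) or (D) as in (G). No smoothness is required for this, whereas equivalence of the experiments does require smoothness [7].

The upper bound rests on a converse to (3.1), which we state separately.

THEOREM 4.2. *Let $K\subset H$ be nonempty and $t>0$.*

(i) *With the infimum taken over random vectors with finitely many values in $K$,*

$$
\log\mathcal E_{t/2}(K)\le\inf_v G_t(v)\le\log\mathcal E_t(K).
$$

(ii) *Let $\alpha,\beta\in(0,1)$, and consider testing $v=0$ against $v\in K$ from the observation $\sqrt t\,v+\xi$. A test of level $\alpha$ with power at least $1-\beta$ throughout $K$ exists if $\mathcal E_{c\beta^2t}(K)>8/\alpha$, and only if $\mathcal E_t(K)\ge(1-\beta)^2/\alpha$.*

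The upper bound in (i) and the necessary condition in (ii) are classical. Matching tests have been built for many particular sets; see [1, 12]. Part (ii) says that the best second moment bound gives the right order of signal strength for every set.

Both theorems are derived from the next lemma. Let $\xi,\xi'$ be independent standard Gaussian vectors in $\mathbb R^N$ and put

$$
\zeta_t=(\xi+i\xi')/\sqrt{2t}.
$$

The law of $\zeta_t$ is invariant under multiplication by $e^{i\vartheta}$. We extend $\langle\cdot,\cdot\rangle$ bilinearly to $\mathbb C^N$. An *exponential sum* is a finite positive linear combination of functions $z\mapsto e^{\langle a,z\rangle}$, $a\in\mathbb R^N$.

LEMMA 4.1. (a) *For every finite nonempty $K\subset\mathbb R^N$ there is an exponential sum $\Phi$ with $E|\Phi(\zeta_t)|^2=1$ and $\Phi^2\ge\mathcal E_t(K)$ on $K$.*

(b) *Let $U=\log\sum_j|\Phi_j|^2$ for finitely many exponential sums $\Phi_j$, and assume that $Ee^{U(\zeta_t)}\le1$. Then $EU(v)\le G_{2t}(v)$ for every random $v\in\mathbb R^N$ with finitely many values.*

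PROOF. (a) For $a,b\in\mathbb R^N$,

$$
E\,e^{t\langle a,\zeta_t\rangle}\,\overline{e^{t\langle b,\zeta_t\rangle}}=\exp\Big(\frac t4\|a+b\|^2-\frac t4\|a-b\|^2\Big)=e^{t\langle a,b\rangle}.
$$

Let $\pi$ be a distribution on $K$ of minimal energy $\mathcal E=\mathcal E_t(K)$, and set

$$
\Phi(z)=\mathcal E^{-1/2}\int e^{t\langle a,z\rangle}\pi(da).
$$

Then $E|\Phi(\zeta_t)|^2=1$. For $b\in K$, the derivative of the energy at $\pi$ in the direction $\delta_b-\pi$ is nonnegative. This means that $\int e^{t\langle a,b\rangle}\pi(da)\ge\mathcal E$, that is, $\Phi(b)^2\ge\mathcal E$.

(b) The logarithm of a sum of squared moduli of holomorphic functions is subharmonic on every complex line. Hence, for all $a\in\mathbb R^N$ and $z\in\mathbb C^N$,

$$
U(a)\le\frac1{2\pi}\int_0^{2\pi}U(a+e^{i\vartheta}z)\,d\vartheta .
$$

The positive part of $U$ grows at most linearly. We may therefore integrate, and rotation invariance gives $EU(v)\le EU(v+\zeta_t)$, with $\zeta_t$ independent of $v$. By the variational formula for the divergence,

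$$
EU(v+\zeta_t)\le\mathcal K\big(\mathrm{law}(v+\zeta_t),\mathrm{law}(\zeta_t)\big)+\log Ee^{U(\zeta_t)} .
$$

Under both laws the imaginary part has the same distribution and is independent of the real part. So the divergence equals $G_{2t}(v)$. □

PROOF OF THEOREM 4.2. For (i), the upper bound is (3.1). For the lower bound, apply Lemma 4.1 at $t/2$ to the support of $v$, with $U=\log|\Phi|^2$.

In (ii), the Cauchy–Schwarz inequality bounds the average power of a level $\alpha$ test by $\sqrt{\alpha I_t(v)}$. This proves necessity.

By weak-\* compactness of the set of randomized tests, it suffices to prove sufficiency for finite $K\subset\mathbb R^N$. We use the Remez inequality on the circle [20]. There is an absolute constant $C_0$ such that, if $q$ is a polynomial of degree at most $k$ and $S$ is a subset of the unit circle of normalized measure at least $\beta$, then

$$
\max_{|w|\le1}|q(w)|\le(C_0/\beta)^k\sup_S|q| .
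$$

Write the signal strength as $2t$. After rescaling and adding artificial imaginary noise, we observe $v+\zeta_t$. Put $\eta=\beta/(4C_0)$ and assume that $\mathcal E_{\eta^2t}(K)>8/\alpha$.

Take $\Phi$ from Lemma 4.1(a) at $\eta^2t$, and expand it into homogeneous polynomials, $\Phi=\sum_{k\ge0}\Phi^{(k)}$. These are orthogonal by rotation invariance. Since $\zeta_t$ has the law of $\eta\zeta_{\eta^2t}$, we get $E|\Phi^{(k)}(\zeta_t)|^2\le\eta^{2k}$. Accept the null hypothesis on the set

$$
A=\big\{z:\ |\Phi^{(k)}(z)|\le\sqrt{2/\alpha}\,(2\eta)^k\ \text{ for all }k\ge0\big\}.
$$

By Markov's inequality the level is at most $\sum_k4^{-k}\alpha/2\le\alpha$.

Suppose that $v+\zeta_t\in A$ with probability greater than $\beta$ for some $v\in K$. By rotation invariance there is $z$ such that $v+e^{i\vartheta}z\in A$ for a fraction at least $\beta$ of the angles. The Remez inequality, applied to $w\mapsto\Phi^{(k)}(v+wz)$, gives $|\Phi^{(k)}(v)|\le\sqrt{2/\alpha}\,2^{-k}$. Hence $\Phi(v)^2\le8/\alpha$, a contradiction. □

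To prove Theorem 4.1 we let the data arrive in continuous time. In (R) and (D), let $\mathcal D_u$ be the data collected by time $u$ when observations arrive at the jumps of an independent unit rate Poisson process. In (G), let $\mathcal D_u$ be the path of a cylindrical Brownian motion with drift $\mu$ up to time $u$. For a random $\mu$, put $\bar\mu(u)=E(\mu\,|\,\mathcal D_u)$.

LEMMA 4.2. *For every prior, every $g\in\mathcal M$ and every $t>0$,*

$$
G_{2t}(\mu-g)\le4t\,E\|\bar\mu(4t)-g\|^2 .
$$

PROOF. Put $v=\mu-g$ and $W_\tau=\sqrt\tau\,v+\xi$. The quantity $G_\tau(v)$ equals $\tau E\|v\|^2/2$ minus the mutual information between $v$ and $W_\tau$. The derivative of this information in $\tau$ is half the minimum mean square error [10]. Therefore

$$
(4.3)\qquad \frac{d}{d\tau}G_\tau(v)=\tfrac12E\|E(v|W_\tau)\|^2 .
$$

The right-hand side is nondecreasing in $\tau$, which proves the lemma in (G).

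In (R) and (D), observe both $\mathcal D_u$ and $W_\tau$, independently given $\mu$. Let $\Psi(u,\tau)$ be the divergence between their joint law under the prior and their joint law when $\mu=g$. Let $\tilde\mu=E(\mu\,|\,\mathcal D_u,W_\tau)$ and $a(u,\tau)=E\|\tilde\mu-g\|^2$.

We have $\Psi(u,\tau)=\sum_ke^{-u}u^k\Psi_k(\tau)/k!$, where $\Psi_k$ is the divergence with exactly $k$ observations. Here $\Psi_k(\tau)=O(k+\tau)$ because the prior is finite. By the chain rule and (4.3), applied conditionally on the observations, the derivatives $\Psi_k'$ are continuous and uniformly bounded. Thus $\Psi$ is continuously differentiable and

$$
\partial_\tau\Psi=a/2 .
$$

Next, $\partial_u\Psi$ is the Poisson average of $\Psi_{k+1}-\Psi_k$. The conditional law of one more observation is $P_{\tilde\mu}$. The chain rule and (3.5) give

$$
a/4\le\partial_u\Psi=E\,\mathcal K(P_{\tilde\mu},P_g)\le a .
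$$

Consequently $x\mapsto\Psi(2x,2t-x)$ is nondecreasing on $[0,2t]$, and

$$
G_{2t}(v)=\Psi(0,2t)\le\Psi(4t,0)\le\int_0^{4t}a(u,0)\,du\le4t\,a(4t,0).\qquad\square
$$

PROOF OF THEOREM 4.1. Put $\bar\mu_k=E(\mu|Z_1,\dots,Z_k)$. The Bayes regret of a prior is $E\Delta(\mu,\bar\mu_n)$, and it is at most $V_n$.

*Lower bound.* Let $g,\mu,\varepsilon$ satisfy (3.2) with $t=4n$. If $k_1$ and $k_2$ are positive semidefinite kernels, then so is $e^{k_1+k_2}-e^{k_1}$, by the Schur product theorem. Together with Jensen's inequality and (3.7), this gives

$$
\mathcal K\big(EP_\mu^{\otimes2n},P_g^{\otimes2n}\big)\le\log Ee^{2nB_g(\mu-g,\mu'-g)}\le\log I_{4n}(\mu-g)\le n\varepsilon/8 .
$$

By the chain rule and (3.6), the left-hand side is at least

$$
\frac14\sum_{k=0}^{2n-1}E\|\bar\mu_k-g\|^2\ge\frac n4\,E\|\bar\mu_n-g\|^2 .
$$

Hence $ED(\bar\mu_n,g)\le\varepsilon/2$. By (3.5), the Bayes regret equals $E\Delta(\mu,g)-ED(\bar\mu_n,g)$, which is at least $\varepsilon/2$.

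For the upper bound we may assume that $R=\sup_{0<t\le n}t\varepsilon_t$ is finite. We proceed in three steps.

*Step 1: a large regret can be detected.* We claim that for every prior, every $g\in\mathcal M$ and $0<t\le n$,

$$
(4.4)\qquad E\Delta(\mu,g)\le\varepsilon_t+\frac{128}t\big(1+G_{2t}(\mu-g)\big).
$$

Work in the span of the values of $\mu-g$. For $j\ge1$, let $K_j$ be the set of those values for which $\Delta(\mu,g)\ge\varepsilon_t+32j/t$. Only finitely many $K_j$ are nonempty, and for these $\mathcal E_t(K_j)\ge e^j$ by Definition 3.1. Let $\Phi_j$ be the corresponding functions from Lemma 4.1(a), let $\Phi_0=1$, and put

$$
U=\log\sum_j2^{-j-1}|\Phi_j|^2 .
$$

Then $Ee^{U(\zeta_t)}\le1$. For a given value of $\mu$, keep only the term with $j=\max\{0,\lfloor t(\Delta(\mu,g)-\varepsilon_t)/32\rfloor\}$. We obtain

$$
U(\mu-g)\ge(1-\log2)(j+1)-1\ge\frac{t(\Delta(\mu,g)-\varepsilon_t)}{128}-1 .
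$$

Lemma 4.1(b) now yields (4.4).

*Step 2: the Bayes regret contracts.* Fix a prior and let $\rho(u)=E\Delta(\mu,\bar\mu(u))$. This function is bounded. Given $\mathcal D_u$, the posterior is again a finite prior, and the later data form a fresh copy of the experiment. Apply (4.4) and Lemma 4.2 conditionally, with $g=\bar\mu(u)$, and then use (3.5):

$$
\begin{aligned}
\rho(u)&\le\varepsilon_t+128/t+512\,E\|\bar\mu(u+4t)-\bar\mu(u)\|^2\\
&\le(R+128)/t+2048\,\big(\rho(u)-\rho(u+4t)\big).
\end{aligned}
$$

With $\theta=1/2048$, this reads

$$
\rho(u+4t)\le(1-\theta)\rho(u)+\theta(R+128)/t .
$$

Take $u_k=n/(2k)$ and $t_k=n/(8k(k+1))$, so that $u_k=u_{k+1}+4t_k$. Iterating over all $k\ge1$, we find

$$
\rho(n/2)\le\frac{8(R+128)}n\sum_{k\ge1}\theta(1-\theta)^{k-1}k(k+1)\le\frac{C(1+R)}n .
$$

In (G), the Bayes regret with $n$ observations equals $\rho(n)\le\rho(n/2)$. In (R) and (D), the loss lies in $[0,9/4]$ and the Bayes risk is nonincreasing in the sample size. Moreover, $\mathcal D_{n/2}$ contains more than $n$ observations with probability at most $2/n$. So the Bayes regret is at most $\rho(n/2)+9/(2n)$. In all cases it is bounded by a number $B=C(1+R)/n$ that does not depend on the prior.

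*Step 3: a single estimator.* Fix $\mu_0\in\mathcal M$. For $\mu\in\mathcal M$, let $S_\mu$ be the set of $\mathcal M$-valued $\hat\mu\in L_2(P_{\mu_0}^{\otimes n};H)$ with $E_\mu\Delta(\mu,\hat\mu)\le2B$. The measures $P_\mu$ are mutually equivalent, so $S_\mu$ is well defined. It is convex, and it is closed by Fatou's lemma. The set $S_{\mu_0}$ is bounded by (3.5), hence weakly compact.

By Step 2 and the minimax theorem for finite parameter sets, any finitely many of the $S_\mu$ have a common element. Therefore all of them do, and $V_n\le2B$. This proves (4.1). Inequality (4.2) follows from (4.1), (3.3) and (3.4). □

REMARK. The factor $1/2$ in Theorem 4.2(i) cannot be increased. Let $K$ consist of $N$ orthonormal vectors and let $t=(2-\delta)\log N$, with $0<\delta<2$. For uniform $v$ and a standard normal $\xi_1$, Jensen's inequality gives $G_t(v)\le E\log(1+N^{-1}e^{t/2+\sqrt t\xi_1})\to0$ as $N\to\infty$. On the other hand, $\mathcal E_{\gamma t}(K)\to\infty$ if $\gamma(2-\delta)>1$. This gap is familiar from Gaussian multiplicative chaos, where necessary conditions on polynomial moments of the kernel were found by Shamov [26].

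The identity in Lemma 4.1(a) is the reproducing property of Bargmann's space [4]. Lemma 4.2 is a continuous analogue of the comparison with erasure channels in [24]. Step 2 is a boosting argument, and links between learning and refutation were developed in computational learning theory in [15, 28]. Note that Step 3 proves the existence of the estimator and does not provide an efficient algorithm.

**5. Examples.** From now on, the constants, including those implicit in $\lesssim$ and $\asymp$, may depend on $s$, $d$, $p$ and the constant $A$ below. The loss is squared, except that Example 1 covers both losses.

5.1. *Applications of Theorem 4.1.* In Examples 1 and 2, we let $g,\mu,\varepsilon$ satisfy (3.2) and write $v=\mu-g$.

1. *Finite dictionaries.* Let $|F|=M\ge2$. Some $f\in F$ is optimal for $\mu$ on an event of probability at least $1/M$. Let $\bar\mu$ be the conditional mean of $\mu$ on this event. By (3.5),

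$$
\varepsilon\le D(\bar\mu,g)-D(\bar\mu,f)\le\|\bar\mu-g\|^2 .
$$

Jensen's inequality then gives $I_t(v)\ge M^{-2}e^{t\varepsilon}$. Thus $\varepsilon_t\le3(\log M)/t$, and we recover the rate $(\log M)/n$ of [13].

2. *Classes with given Kolmogorov widths.* Assume that $\operatorname{diam}\mathcal M\le2$ and that, for each $m\ge1$,

$$
(5.1)\qquad F\text{ lies within distance }Am^{-1/p}\text{ of a subspace of dimension at most }m .
$$

Put $T=t\varepsilon/32$. We may assume $T\ge1$, since otherwise $\varepsilon\le32/t$.

Let $\Pi$ be an orthogonal projection of rank $m$ and let $b=tE\|\Pi v\|^2/m$. Gaussian laws maximize entropy for a given second moment, so (3.1) implies

$$
T\ge G_t(\Pi v)\ge\frac m2\big(b-\log(1+b)\big)\ge\frac{mb^2}{4(1+b)} .
$$

Hence

$$
(5.2)\qquad E\|\Pi v\|^2\le\big(4T+2\sqrt{mT}\big)/t .
$$

Let $\Pi_j$ project onto the span of $g$ and of the subspaces in (5.1) for $m=1,2,4,\dots,2^j$. Its rank is at most $2^{j+1}$. Choose $J$ with $2^J\le T<2^{J+1}$. For every $f\in F$,

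$$
2\langle v,f-g\rangle-\|f-g\|^2\le\|\Pi_Jv\|^2+2\langle v,f-\Pi_Jf\rangle\le\|\Pi_Jv\|^2+2A\sum_{j>J}2^{-(j-1)/p}\|\Pi_jv\| .
$$

The supremum of the left-hand side over $f$ is $\Delta(\mu,g)\ge\varepsilon$. By (5.2), $E\|\Pi_Jv\|^2\le\varepsilon/4$. Taking expectations and using (5.2) and $\|v\|\le2$, we get

$$
\varepsilon\lesssim\sum_{j>J}2^{-j/p}\min\big\{1,(2^j\varepsilon/t)^{1/4}\big\}.
$$

The sum is $\lesssim(t\varepsilon)^{-1/p}\varepsilon^{1/2}$ if $p<4$, and $\lesssim(\varepsilon/t)^{1/p}$ if $p>4$. If $p=4$, it is $\lesssim(\varepsilon/t)^{1/4}\log(2t)$. Solving for $\varepsilon$ and applying (4.1) gives the following.

COROLLARY 5.1. *Assume (5.1) and $\operatorname{diam}\mathcal M\le2$. In all three models, $V_n(F)\lesssim n^{-2/\max(p+2,\,2p-2)}$ if $p\ne4$, and $V_n(F)\lesssim n^{-1/3}\log^{4/3}(2n)$ if $p=4$.*

3. *Hölder classes with known design.* Let $F=\Sigma$ and $\mathcal M=\{\mu:|\mu|\le1/2\}$. Piecewise Taylor approximation gives (5.1) for every design $\nu$, with the same $A$.

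For a lower bound, let $\nu$ be uniform. Fix a smooth function $\varphi\ne0$ with $|\varphi|\le1$, supported inside the unit cube and orthogonal to polynomials of degree at most $\ell$. Put $\kappa=\int\varphi^2$. Divide $[0,1]^d$ into $m$ equal cubes $Q$, let $\varphi_Q$ be $\varphi$ transported to $Q$, and set

$$
(5.3)\qquad u_\sigma=\sum_Q\sigma_Q\varphi_Q,\qquad a=c_0m^{-1/p}.
$$

Here the $\sigma_Q$ are independent random signs, and $c_0\le1/2$ is so small that $au_\sigma\in\Sigma$ always.

Take $g=0$ and $\mu=bu_\sigma$ with $a\le b\le1/2$. Then

$$
\Delta(\mu,0)\ge\kappa ab,\qquad I_t(\mu)=\cosh^m(t\kappa b^2/m)\le\exp\big(t^2\kappa^2b^4/(2m)\big).
$$

So $\varepsilon_t\ge\kappa ab$ whenever $16tb^3\le am$. The choice $b=a$, $m\asymp t^{p/(p+2)}$ gives $\varepsilon_t\gtrsim t^{-2/(p+2)}$. For $p>1$, the choice $b=1/2$, $m\asymp t^{p/(p-1)}$ gives $\varepsilon_t\gtrsim t^{-1/(p-1)}$.

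COROLLARY 5.2. *In models (G) and (R), with $H=L_2([0,1]^d)$ and $\mathcal M=\{\mu:|\mu|\le1/2\}$,*

$$
V_n(\Sigma)\asymp\begin{cases}n^{-2s/(2s+d)},&s>d/4,\\ n^{-s/(d-s)},&s<d/4.\end{cases}
$$

*For $s=d/4$, the rate is $n^{-1/3}$ up to a factor of at most $\log^{4/3}(2n)$.*

4. *Entropy does not determine the rate.* Keep the same $H$ and $\mathcal M$, and let $p>2$. Take distinct Rademacher functions $r_{j,i}$, for $j\ge1$ and $1\le i\le N_j=\lceil\exp(2^{jp})\rceil$. Let $F_p$ consist of $0$ and all the functions $2^{-j}r_{j,i}$. Like $\Sigma$, this class has entropy of order $\delta^{-p}$ in both $L_2$ and $L_\infty$.

Let $j\ge1$ be minimal with $2^{jp}\ge t$. Take $g=0$ and $\mu=r_{j,i}/2$ with $i$ uniform. Then $\Delta(\mu,0)\ge2^{-j-1}$ and $I_t(\mu)\le1+e^{t/4}/N_j\le2$. Thus (3.2) holds with $\varepsilon=2^{-j-1}$ for large $t$.

COROLLARY 5.3. *For $p>2$ and large $n$, $V_n(F_p)\gtrsim n^{-1/p}$.*

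So the bound of [25] cannot be improved in terms of entropy alone. The Hölder class, which has the same entropy, has a polynomially smaller regret.

5.2. *Unknown design.* We turn to the distribution-free setting of [25]. Let $V_n^*(\Sigma)$ be the minimax regret over all distributions of $(X,Y)$ on $[0,1]^d\times[-1,1]$. Here $\mu(X)=E(Y|X)$, the norm is that of $L_2(P_X)$, and the estimator is unrestricted. Theorem 4.1 does not cover this setting, and we do not have a formula for arbitrary classes. For Hölder classes we determine the rate directly.

THEOREM 5.1. *For all $s>0$ and $d\ge1$,*

$$
V_n^*(\Sigma)\asymp\begin{cases}n^{-2s/(2s+d)},&s\ge d/3,\\ n^{-2s/(2d-s)},&s\le d/3.\end{cases}
$$

Corollary 5.1 is uniform in the design, and after halving $Y$ it applies to all $|\mu|\le1$. Hence, for $s<d/3$, knowing the design improves the worst-case regret by a power of $n$.

PROOF. Write the claimed rate as $\psi=n^{-2/\max(p+2,\,2p-1)}$.

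*The estimator.* It suffices to treat two independent samples of size $n$. Let $T_jf$ be the piecewise Taylor polynomial of $f$ of degree $\ell$ on the $m_j=2^{jd}$ dyadic cubes of level $j$. With $\delta_j=2^{-js}$, we have $\|f-T_jf\|_\infty\lesssim\delta_j$ for $f\in\Sigma$.

On a cube $Q$ of level $j$ with centre $x_Q$, let $\phi_Q(x)$ be the vector of monomials of degree at most $\ell$ in $2^j(x-x_Q)$, multiplied by a constant so that $|\phi_Q|\le1$. Then $f_j=T_jf-T_{j-1}f$ equals $\theta_Q^\top\phi_Q$ on $Q$, with $|\theta_Q|\lesssim\delta_j$.

Let $J$ and $J'$ be the first levels at which $\delta_j\le\sqrt\psi$ and $\delta_j\le\psi$, respectively. Put $x_j=\delta_j/\sqrt\psi$ and $y_j=\psi/\delta_j$. On $J\le j\le J'$, both sequences are geometric and bounded by constants. Moreover,

$$
(5.4)\qquad m_j/n\lesssim\psi\,x_j^{-3}.
$$

Indeed, both sides are geometric in $j$. At the two endpoints, (5.4) reduces to $n\gtrsim\psi^{-(p+2)/2}$ and $n\gtrsim\psi^{-(2p-1)/2}$, which hold by the choice of $\psi$.

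From the first sample, compute the least squares estimator $g$ over the closure $\mathcal G$ of $T_J\Sigma$. Let $\hat b_Q$ be the average of $(Y_i-g(X_i))\phi_Q(X_i)$ over the points of the second sample that fall in $Q$, or zero if there are none. Let $h_j=\hat b_Q^\top\phi_Q$ on each cube $Q$ of level $j$. Define

$$
\hat\mu=g+\sum_{J<j\le J'}w_jh_j,\qquad w_j=\tau\big(x_j^{7/4}+\sqrt{\psi y_j}\big),
$$

where the constant $\tau>0$ is so small that $\sum_jw_j\le1/2$. All sums over $j$ below have this range.

*Upper bound.* For bounded responses and any design, least squares over a uniformly bounded convex subset of an $N$-dimensional space has expected excess risk $O(N/n)$; see [14], Section 5.1. Let $g^*$ be the projection of $\mu$ onto $\mathcal G$. By (5.4), $m_J/n\lesssim\psi$. Using convexity, we get

$$
E\|g-g^*\|^2\le E\|g-\mu\|^2-\|g^*-\mu\|^2\lesssim\psi .
$$

Fix $f\in\Sigma$ and put $v=\mu-g$. Since $\langle\mu-g^*,T_Jf-g^*\rangle\le0$,

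$$
\|\mu-f\|^2\ge\|\mu-g^*\|^2-2\langle v,f-T_Jf\rangle-2\langle g-g^*,f-T_Jf\rangle .
$$

We have $\|f-T_Jf\|_\infty\lesssim\sqrt\psi$ and $\|f-T_{J'}f\|_\infty\lesssim\psi$, and $v$ is bounded. Therefore

$$
(5.5)\qquad E\|v\|^2-\|\mu-f\|^2\le2\sum_jE\langle v,f_j\rangle+C\psi .
$$

Now condition on the first sample, and discard cubes of probability zero. Let $p_Q=P_X(Q)$, let $N_Q$ be the number of points of the second sample in $Q$, and let $q_Q=P(N_Q\ge1)$. Put

$$
b_Q=E\big(v(X)\phi_Q(X)\,|\,X\in Q\big),\qquad B_j=\sum_{Q\text{ of level }j}p_Qq_Q|b_Q|^2 .
$$

For binomial variables, $q_Q\ge\frac12\min(1,np_Q)$ and $E[\mathbb 1_{\{N_Q\ge1\}}/N_Q]\le\min\{1,2/(np_Q)\}$. Conditioning on $N_Q$, we obtain

$$
E\langle v,h_j\rangle=B_j,\qquad E\|h_j\|^2\le B_j+\sigma_j^2,\qquad\sigma_j^2=C\min(1,m_j/n).
$$

By the Minkowski and Cauchy–Schwarz inequalities and $\sum_jw_j\le1/2$,

$$
E\Big\|\sum_jw_jh_j\Big\|^2\le\sum_jw_jB_j+2\Big(\sum_jw_j\sigma_j\Big)^2 .
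$$

Hence

$$
(5.6)\qquad E\|\mu-\hat\mu\|^2\le\|v\|^2-\sum_jw_jB_j+2\Big(\sum_jw_j\sigma_j\Big)^2 .
$$

On the other hand, $\langle v,f_j\rangle=\sum_Qp_Q\theta_Q^\top b_Q$ and $\sum_Qp_Q/q_Q\le2(1+m_j/n)$. Thus

$$
(5.7)\qquad 2\langle v,f_j\rangle\le C\delta_j\sqrt{B_j(1+m_j/n)}\le w_jB_j+C'\delta_j^2(1+m_j/n)/w_j .
$$

When (5.5)–(5.7) are combined, the terms $w_jB_j$ cancel, and

$$
E\|\mu-\hat\mu\|^2-\|\mu-f\|^2\lesssim\psi+\sum_j\frac{\delta_j^2(1+m_j/n)}{w_j}+\Big(\sum_jw_j\sigma_j\Big)^2 .
$$

By (5.4), $\delta_j^2(1+m_j/n)\lesssim\psi(x_j^2+\sqrt\psi\,y_j)$ and $\sigma_j\lesssim\min(1,\sqrt\psi\,x_j^{-3/2})$. It follows that

$$
\frac{\delta_j^2(1+m_j/n)}{w_j}\lesssim\psi\big(x_j^{1/4}+y_j^{1/2}\big),\qquad w_j\sigma_j\lesssim\sqrt\psi\big(x_j^{1/4}+y_j^{1/2}\big).
$$

Summing the geometric series shows that the regret is $\lesssim\psi$.

*Lower bound.* Example 3 gives $V_n^*\gtrsim n^{-2/(p+2)}$, so we may assume $p>3$. We hide informative light atoms among uninformative heavy ones, a device taken from lower bounds for two-sample testing [5].

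For an integer $k\ge2$, take $m=nk$ points of $[0,1]^d$ at mutual distances $\gtrsim m^{-1/d}$. For a small enough $c_0\le1/2$ and $a=c_0m^{-1/p}$, every assignment of values in $\{0,\pm a\}$ to these points extends to an element of $\Sigma$.

Independently, make each point $x$ *heavy* with probability $1/(k+1)$ and *light* otherwise. A heavy point has weight $k$ and $\mu(x)=0$. A light point has weight $1$ and $\mu(x)=\pm1/2$ with a random sign. Let $W\ge m$ be the total weight, let $p_x=P_X(\{x\})$ be the weight of $x$ divided by $W$, and let $Y=\pm1$.

If $h$ points are heavy, the light points have mass $(m-h)/(m+(k-1)h)$. This is convex in $h$, so its mean is at least $1/2$. Compare $\hat\mu$ with an $f\in\Sigma$ equal to $2a\mu$ at the $m$ points, and minimize over each $\hat\mu(x)$ given the sample $\mathcal S$. This gives

$$
(5.8)\qquad V_n^*\ge\frac{a-a^2}2-E\sum_x\frac{\big(E[p_x\mu(x)\,|\,\mathcal S]\big)^2}{E[p_x\,|\,\mathcal S]} .
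$$

Unobserved points contribute zero to the sum, by symmetry.

Let $x$ be observed $N\ge1$ times. Fix the types of all other points, and change $x$ from light to heavy. The prior probability is multiplied by $1/k$. The likelihood of the design points is multiplied by $k^N(1+(k-1)/W)^{-n}\ge k^N/e$, and that of the labels by at least $(2/3)^N$. So the posterior probability is multiplied by at least $2/(3e)$. At the same time, $p_x$ is multiplied by at least $k/2$.

Put $\lambda_x=E[p_x\mathbb 1_{\{x\text{ light}\}}|\mathcal S]\le1/m$. Then

$$
E[p_x|\mathcal S]\ge k\lambda_x/(3e),\qquad\big|E[p_x\mu(x)|\mathcal S]\big|\le\lambda_x/2 .
$$

Each of the at most $n$ observed points thus contributes at most $3/(km)$ to the sum in (5.8). Hence $V_n^*\ge a/4-3/k^2$.

Take $k=\lceil Cn^{1/(2p-1)}\rceil$ with $C$ so large that $k\ge2$ and $ak^2\ge24$. Then $V_n^*\ge3/k^2\gtrsim n^{-2/(2p-1)}$. □

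**6. Proof of Proposition 2.1.** Take $\mu=u_\sigma/2$, with $u_\sigma$ and $a$ as in (5.3). For any $\hat f\in\Sigma$,

$$
\|\hat f-\mu\|^2-\|au_\sigma-\mu\|^2\ge\frac{\kappa a}2-\sum_Q\sigma_Q\langle\varphi_Q,\hat f\rangle .
$$

Since $\varphi_Q$ is orthogonal to the Taylor polynomial of $\hat f$ on $Q$, we have $|\langle\varphi_Q,\hat f\rangle|\le Cm^{-1-1/p}$. Given the sample, the sign of a cube containing no design point is still symmetric, and at most $n$ cubes contain a design point. Averaging over $\sigma$ and the sample therefore bounds the regret from below by

$$
\big(\kappa c_0/2-Cn/m\big)\,m^{-1/p}.
$$

It remains to choose $m\asymp n$ with $Cn/m\le\kappa c_0/4$. □
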